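\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ran}{\R_{an}}
\newcommand{\Rae}{\R_{an,exp}}
\newcommand{\RLN}{\R_{LN}}
\newcommand{\CC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\fF}{\mathfrak F}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}
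\newcommand{\dd}{\mathrm d}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\teta}[2]{\vartheta\!\left[\begin{smallmatrix}#1\\#2\end{smallmatrix}\right]}

\title[Sharp o-minimality of theta functions]{Sharp o-minimality of restricted theta functions and log-Noetherian functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Peterzil and Starchenko proved that the Riemann theta functions, restricted to suitable fundamental sets, are definable in $\Rae$. We prove that they are definable in a sharply o-minimal structure, so that the sets defined from them obey bounds which are polynomial in the degree. More generally, we prove that the Pfaffian closure of the structure generated by log-Noetherian functions is sharply o-minimal, which settles a conjecture of Binyamini. We also prove Wilkie's conjecture on algebraic points for this structure.
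\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove a B\'ezout theorem for all sets which can be defined from restricted theta functions by first order formulas. Peterzil and Starchenko \cite{PS} showed that these functions, and with them the uniformizations of the moduli space and of families of abelian varieties, are definable in the o-minimal structure $\Rae$. Their theorem was later extended to Shimura varieties \cite{KUY}, mixed Shimura varieties \cite{Gao} and period maps \cite{BKT}.

Definability in $\Rae$ gives finiteness, but does not say how the bounds grow with the degrees of the equations. Binyamini \cite{LN} placed these uniformizations in a smaller structure $\R_{LN,exp}$, generated by the exponential and the \emph{log-Noetherian} functions, and obtained primitive recursive bounds there. Polynomial bounds are the subject of \emph{sharp o-minimality} \cite{ICM,BNZ1}. This property fails for $\Rae$. It is known for restricted Pfaffian functions \cite{BV,BNZ1} and, by recent work of Binyamini, Carmon and Novikov \cite{BCN}, it survives the addition of $\exp$ to an analytically generated structure. For the modular function $j$ and for theta functions with variable $\tau$ it has remained open. Polynomial bounds were known for the zeros of $P(\tau,j(\tau))$ \cite{Ar}, and for leaves of foliations over number fields, where they also depend on heights and on the distance to improper intersections \cite{Bfol}.

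Here is the setting. Let $\CH_g$ be the Siegel upper half space and $\fF_g$ the Siegel fundamental set. For a polarization type $D$ and $\tau\in\CH_g$ put $\CE^D_\tau=\C^g/(\tau\Z^g+D\Z^g)$, and for $V\sub\CH_g$ put
\[\CX^D(V)=\{(\tau r+Dr',\tau):\tau\in V,\ r,r'\in[0,1]^g\}.\]
Let $J$ be a map from $\CH_g$ to projective space, given by modular forms, which embeds $Sp(2g,\Z)\backslash\CH_g$. We call a structure \emph{sharp} if it is sharply o-minimal and has sharp cell decomposition; the definitions are in Section \ref{s-sharp}. The three main theorems of \cite{PS} have the following strengthening (see Theorems \ref{theta} and \ref{emb}).

\begin{thm}\label{main1}
There is a sharp structure with sharp derivatives in which, for every $g$ and every polarization type $D$, the following are definable:
\begin{enumerate}[(a)]
\item the restriction of $\teta ab$ to $\CX^D(\fF_g)$, for all $a,b\in\R^g$;
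\item the restriction of $J$ to an open set containing $\fF_g$;
\item a family of projective embeddings of the varieties $\CE^D_\tau$, where $\tau$ ranges over an open set containing a fundamental set for the type $D$.
\end{enumerate}
\end{thm}

For example, fix a formula in these functions, with any quantifiers, and substitute into it polynomials of degree at most $d$. The set which it defines has at most $Cd^C$ connected components, where $C$ depends neither on $d$ nor on the coefficients.

The structure we use is the Pfaffian closure of the structure $\RLN$ generated by log-Noetherian functions, and the main part of the paper is the proof of the following (see Section \ref{s-LN}).

\begin{thm}\label{main2}
The Pfaffian closure $\CP(\RLN)$ is sharp and has sharp derivatives.
\end{thm}

Sharp o-minimality passes to reducts, so this proves Binyamini's conjecture \cite[Section 1]{LN} that $\R_{LN,PF}$, the expansion of $\RLN$ by Pfaffian functions over it, is sharply o-minimal. By \cite{LN}, that structure defines the restricted Noetherian functions and the Q-functions, whose sharp o-minimality was conjectured in \cite{ICM}, as well as period maps and the uniformizations of all Shimura varieties. It also defines the unrestricted Pfaffian functions. Together with the counting theorem of Binyamini, Novikov and Zak (Fact \ref{count}), Theorem \ref{main2} gives Wilkie's conjecture for all of these.

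\begin{cor}\label{main3}
Let $X$ be definable in $\CP(\RLN)$, of format $\CF$ and degree $d$. Outside the connected semialgebraic subsets of $X$ of positive dimension, $X$ has at most $\poly_\CF(d,k,\log H)$ algebraic points of degree at most $k$ and height at most $H$.
\end{cor}

The proof has two main ingredients. The first is a substitute, in higher codimension, for the Rolle argument in Khovanskii's theory \cite{Kh}: if the derivative of a map agrees with a semialgebraic form up to a small \emph{relative} error, then its fibers have polynomial size (Theorem \ref{valence}). This applies to the local first integrals of every Noetherian system. A different topological method was used by Gabrielov and Khovanskii \cite{GK} for the multiplicity of an isolated solution. The second ingredient transfers polynomial bounds from existential formulas to all formulas (Theorem \ref{compl}). As in Wilkie's theorem of the complement \cite{Wi} we approximate arbitrary sets by simpler ones, but we take o-minimality as known and work with distance functions.

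We do not optimize the exponents and we make no claim of effectivity. In particular, we do not compare the format which we assign to a log-Noetherian function with the one in \cite{LN}. For o-minimality our reference is \cite{vdD}.

\section{Conventions and notations}

\subsection{Conventions}
Structures expand the real field, and definability is with parameters. A property holds \emph{generically} on a definable set if it holds outside a definable subset of smaller dimension. A solution of $n$ equations in $n$ unknowns is \emph{nondegenerate} if the Jacobian does not vanish at it. We write $O_a(1)$ for a bound depending only on $a$, and $\poly_a(d)$ for a polynomial in $d$ depending only on $a$.

An object has \emph{complexity} $(\CF,d)$ if it has format $\CF$ and degree $d$. In an argument whose data have complexity $(\CF,d)$, \emph{controlled} means of complexity $(O_\CF(1),\poly_\CF(d))$, and a \emph{polynomial} number or degree is one bounded by $\poly_\CF(d)$. These bounds never depend on real parameters.

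\subsection{Notations}\ \par\smallskip
\noindent\begin{tabular}{ll}
$|x|$, $\|x\|$ & The Euclidean norm and the maximum norm\\
$\Cl(X)$, $\Int(X)$ & Closure and interior\\
$\delta_X$ & The function $\min(1,\dist(\cdot,X)^2)$\\
$\partial f(x)$ & The Clarke gradient (Section \ref{s-leaves})\\
$\CP(\CS)$ & The Pfaffian closure of $\CS$ (Section \ref{s-sharp})\\
$T_m$ & A truncated tube in $\C^g\times\CH_g$ (Section \ref{s-theta})
\end{tabular}

\section{Sharply o-minimal structures}\label{s-sharp}

We collect here the definitions and results which we need from \cite{BNZ1}, \cite{BNZ2} and \cite{Sp}.

\begin{defn}\label{def-sharp}
Let $\Omega_{\CF,d}$ be an increasing, exhaustive double filtration of the definable sets of an o-minimal structure. Members of $\Omega_{\CF,d}$ have \emph{format} $\CF$ and \emph{degree} $d$, and functions are identified with their graphs. The filtration is \emph{presharp} if:
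\begin{enumerate}[(i)]
\item a subset of $\R^n$ has format at least $n$, and the zero set of a polynomial $P$ on $\R^n$ is in $\Omega_{n,\deg P}$;
\item complements, projections and products with $\R$ raise the format by one, and the union or intersection of two sets raises the format by one and adds the degrees;
\item a subset of $\R$ in $\Omega_{\CF,d}$ has at most $\poly_\CF(d)$ components.
\end{enumerate}
It is \emph{sharply o-minimal} if in addition complements, projections, and unions and intersections of any finite number of sets preserve the format. It has \emph{sharp cell decomposition} if any $k$ subsets of $\R^n$ in $\Omega_{\CF,d}$ admit a compatible decomposition into $\poly_\CF(d,k)$ controlled cells. It has \emph{sharp derivatives} if for every function $f$ in $\Omega_{\CF,d}$ the derivative $\partial^\alpha f$, on the open set where $f$ is $C^{|\alpha|}$, has format $O_\CF(1)$ and degree $\poly_\CF(d,|\alpha|)$.
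\end{defn}

\begin{fact}\label{presharp}
A structure with a presharp filtration $\Omega$ has a sharp filtration $\Omega'$ in which the sets of $\Omega_{\CF,d}$ are controlled. Every set of $\Omega'_{\CF,d}$ is a union of polynomially many projections of connected components of sets which are controlled in $\Omega$.
\end{fact}

This is the main theorem of \cite{BNZ1}; the second sentence is the equivalence of $\Omega'$ with the filtration called $\Omega^*$ there.

In a sharp structure, formulas of bounded length define controlled sets, and so do unions of polynomially many cells. The locus where a function is not $C^2$ is given by such a formula. By induction on dimension, a definable set is therefore a disjoint union of polynomially many controlled $C^2$ cells, each the image of some $\R^k$ under a controlled $C^2$ diffeomorphism. The real field is sharp. There the cells can be taken smooth, and each is given by sign conditions of polynomial total degree \cite{BPR}.

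\begin{fact}[{\cite[Theorem 1]{BNZ2}}]\label{count}
The bound of Corollary \ref{main3} holds in every sharp structure with sharp derivatives.
\end{fact}

Let $\omega$ be a nowhere vanishing $C^1$ one-form on an open set $U\sub\R^n$. A \emph{Rolle leaf} of $\omega$ is a connected embedded integral hypersurface $L$, closed in $U$, such that $\omega(\gamma')$ vanishes somewhere on every $C^1$ path $\gamma$ in $U$ with both ends on $L$. Given $\CS=\CS_0$, let $\CS_{i+1}$ be the expansion of $\CS_i$ by the Rolle leaves of all $\CS_i$-definable forms. The union of the $\CS_i$ is the \emph{Pfaffian closure} $\CP(\CS)$.

\begin{fact}[\cite{Sp}]\label{speis}
If $\CS$ is o-minimal then so is $\CP(\CS)$.
\end{fact}

\section{Maps whose derivative is nearly semialgebraic}

In this section we prove the theorem on which all our bounds rest. The map $\phi$ in it is not assumed to be definable.

\begin{thm}\label{valence}
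For every $N$ there is $\eps_N>0$ with the following property. Let $V$ be a smooth semialgebraic manifold and $\theta$ a continuous semialgebraic $\R^N$-valued one-form on $V$, injective on every tangent space, both of complexity $(\CF,d)$. If $\phi:V\to\R^N$ is smooth and
\begin{equation}\label{near}
|\dd\phi(v)-\theta(v)|\le\eps_N|\theta(v)|\qquad\text{for all }v\in TV,
\end{equation}
then every fiber of $\phi$ has at most $\poly_\CF(d)$ points.
\end{thm}

By a \emph{$k$-chain} in an open set $V\sub\R^m$ we mean a finite integer combination of oriented smooth semialgebraic $k$-cells with compact closure in $V$. We view it as a current \cite[4.1]{Fe}, so that sets of smaller dimension are ignored. It is controlled if its cells are controlled and their number and coefficients are polynomially bounded.

\begin{fact}\label{chains}
The restriction of a controlled chain to a controlled semialgebraic set is a controlled chain. The boundary of a controlled chain is a controlled chain, supported in the frontiers of its cells.
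\end{fact}

The first statement is cell decomposition. The second follows from Stokes' formula for semialgebraic chains \cite{HLTV} and the triangulation theorem, whose complexity is polynomial in fixed dimension \cite[Section 5.7]{BPR}.

\begin{proof}[Proof of Theorem \ref{valence}]
\ \par\smallskip
\noindent{\bf The special case: $\dim V=N=m$.}
We use induction on $m$, and call the constant in this case $\eta_m\le1/2$. The case $m=0$ is clear.

By \eqref{near}, $\phi$ is a local diffeomorphism. So if one fiber has at least $s$ points then so do all nearby fibers, and almost all of these avoid any given finite set of cells of dimension less than $m$. After cell decomposition we may therefore assume that $V$ is open in $\R^m$. It is exhausted by the compact sets
\[K=\{x:|x|\le R,\ \dist(x,\R^m\setminus V)\ge1/R\},\]
which are controlled uniformly in $R$. Let $c$ be the $m$-chain $K$, oriented by the sign of $\det\theta$, which is also the sign of $\det\dd\phi$. The current $\phi_*c$ has density $y\mapsto\#(K\cap\phi^{-1}(y))$, and it suffices to bound this density almost everywhere.

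\smallskip
\noindent\emph{Step 1: a finite set of directions.}
Choose disjoint finite subsets $E_1,\dots,E_m$ of the curve $\{(1,t,\dots,t^{m-1})\}$ such that
\[\#E_{k+1}>(m-1)\#\CW_k,\qquad\text{where }\CW_k=E_1\times\dots\times E_k\]
and $\CW_0$ consists of the empty word. A word $\alpha\in\CW_k$ spans a subspace $\langle\alpha\rangle$ of dimension $k$. A linear hyperplane contains at most $m-1$ points of the curve. Hence, by compactness, there is $\rho>0$ depending only on $m$ such that for $k<m$ and any $\#\CW_k$ linear hyperplanes, some $e\in E_{k+1}$ is at distance at least $\rho|e|$ from all of them.

Put $\kappa_k=(1+1/\rho)^{-k}$. Call a subspace $L\sub\R^m$ \emph{transverse} to $\alpha\in\CW_k$ if $|w+a|\ge\kappa_k|w|$ for all $w\in L$ and $a\in\langle\alpha\rangle$. This is a closed condition on $L$ and passes to subspaces. We claim:
\begin{itemize}
\item[$(*)$] If $\dim L=m-k-1$, there is $e\in E_{k+1}$ such that $L$ is transverse to $\alpha e$ for every $\alpha\in\CW_k$ to which it is transverse.
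\end{itemize}
Indeed, put each $L+\langle\alpha\rangle$ in a hyperplane and choose $e$ as above. If $r=|w+a+te|$ then $r\ge\rho|te|$, so $\kappa_k|w|\le|w+a|\le(1+1/\rho)r$.

\smallskip
\noindent\emph{Step 2: iterated boundaries.}
For $\alpha\in\CW_k$ we construct a controlled $(m-k)$-chain $c_\alpha$ such that, generically on its support, $\theta$ maps the tangent space to a subspace transverse to $\alpha$. We start with $c_\emptyset=c$.

Suppose that the $c_\alpha$ are given for some $k<m$. Whitney's condition (a) holds generically, so a generic tangent space to the support of $\partial c_\alpha$ is contained in a limit of generic tangent spaces to that of $c_\alpha$. Since $\theta$ is continuous, its image under $\theta$ is again transverse to $\alpha$. Let $Y$ be the union of the supports of the $\partial c_\alpha$, $\alpha\in\CW_k$. Partition $V$ into controlled sets $X_e$, $e\in E_{k+1}$, by assigning to each $C^1$ point $x$ of $Y$ the first $e$ which satisfies $(*)$ for $L=\theta(T_xY)$, and to all other points a fixed $e$. Let $r_e$ denote restriction to $X_e$, and put
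\[c_{\alpha e}=r_e\partial c_\alpha.\]
These chains have the required property.

The partition does not depend on $\alpha$. Thus $c_{e_1\dots e_k}=r_{e_k}\partial\cdots r_{e_1}\partial c$, where $\sum_{e\in E_i}r_e$ is the identity. As $\partial\partial=0$, we get
\begin{equation}\label{sums}
\sum_{e_k}c_{e_1\dots e_k}=\partial c_{e_1\dots e_{k-1}},\qquad
\sum_{e_i}c_{e_1\dots e_k}=0\quad(i<k).
\end{equation}

\smallskip
\noindent\emph{Step 3: cones.}
For a chain $b$ and a word $\alpha=e_1\dots e_k$, let $[b;\alpha]$ be the image of the current $[0,\infty)^k\times b$ under
\[(t,x)\mapsto\phi(x)+t_1e_1+\dots+t_ke_k.\]
Each $e_i$ has first coordinate $1$, so this map is proper on the support, and $[b;\alpha]$ is supported in a half space $\{y_1\ge-C\}$. We have
\[\partial[b;\alpha]=\sum_{i=1}^k(-1)^i[b;e_1\dots\widehat{e_i}\dots e_k]+(-1)^k[\partial b;\alpha].\]
Put $A_k=\sum_{\alpha\in\CW_k}[c_\alpha;\alpha]$ and $B_k=\sum_{\alpha\in\CW_k}[\partial c_\alpha;\alpha]$, with $B_{-1}=B_m=0$. By \eqref{sums}, $\partial A_k=(-1)^k(B_{k-1}+B_k)$. Hence $A_0+\dots+A_m$ is an $m$-current in $\R^m$ without boundary. It is therefore constant, and since it is supported in a half space it vanishes. So
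\begin{equation}\label{cones}
\phi_*c=-\sum_{k=1}^m\sum_{\alpha\in\CW_k}[c_\alpha;\alpha].
\end{equation}

\smallskip
\noindent\emph{Step 4: the induction.}
Fix $\alpha\in\CW_k$ with $k\ge1$, and let $q$ be the orthogonal projection onto $\langle\alpha\rangle^\perp\cong\R^{m-k}$. After refining, transversality holds at every point of every cell $C$ of $c_\alpha$. Then $q\theta$ is injective on the tangent spaces of $C$, and for $v\in TC$
\[|\dd(q\phi)(v)-q\theta(v)|\le\eta_m|\theta(v)|\le(\eta_m/\kappa_k)|q\theta(v)|.\]
Take $\eta_m=\min_{1\le k\le m}\kappa_k\eta_{m-k}$. By induction, the fibers of $q\phi$ on $C$ have polynomial size. If $\phi(x)+\sum t_ie_i=y$ then $q\phi(x)=qy$, and $x$ determines $t$. By the area formula, the density of $[c_\alpha;\alpha]$ is polynomially bounded. The number of terms in \eqref{cones} depends only on $m$, so the special case follows.

\medskip
\noindent{\bf The general case.}
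Let $m=\dim V\le N$. There is $\kappa>0$, depending only on $N$, such that each $m$-dimensional subspace of $\R^N$ has a coordinate projection $q$ onto $\R^m$ with $|qw|>\kappa|w|$ on its nonzero vectors. Cover $V$ by the controlled open sets on which a given $q$ has this property for $\theta(T_xV)$, and apply the special case to $q\phi$ and $q\theta$. We may take $\eps_N=\kappa\min_{m\le N}\eta_m$.
\end{proof}

\section{B\'ezout bounds for log-Noetherian functions}

We apply Theorem \ref{valence} first to differential systems without singularities. Logarithmic singularities are then reduced to this case by the argument principle.

\subsection{Noetherian functions}

\begin{thm}\label{noeth}
For every $M$ there is $r>0$ with the following property. Let $B\sub\R^n$ be a ball of radius at most $r$ and let $F:B\to\R^N$ satisfy $\partial F/\partial x_j=G_j(F)$, where the $G_j$ are polynomial maps. Assume that $n$, $N$, $\sup|F|$ and the degrees and absolute values of the coefficients of the $G_j$ are at most $M$. If $P_1,\dots,P_n$ are polynomials of degree at most $d$, then $P_1(F)=\dots=P_n(F)=0$ has at most $\poly_M(d)$ nondegenerate solutions in $B$.
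\end{thm}

\begin{proof}
Center $B$ at $0$, and view $G_j$ as a vector field $\xi_j$ on $\R^N$. Let $Z$ be the zero set of the smallest ideal which contains the components of all $[\xi_i,\xi_j]$ and is stable under the $\xi_j$. Hilbert's basis theorem, with the coefficients of the $G_j$ as indeterminates, shows that $Z$ has complexity $O_M(1)$. It contains $F(B)$. By analyticity it is invariant under the flow of every constant combination of the $\xi_j$.

For $x\in B$ and $|y|<M+1$ solve
\[u'(t)=\sum_ix_iG_i(u(t)),\qquad u(1)=y,\]
and put $\phi(x,y)=u(0)$. If $r$ is small in terms of $M$ then $\phi$ is defined and analytic, and $A=\partial\phi/\partial y$ is within $\eps_N$ of the identity in operator norm. Clearly $\phi(x,F(x))=F(0)$.

Let $y\in Z$. The derivative $w(t)$ of $u(t)$ along $\partial/\partial x_j+\xi_j$ solves
\[w'=G_j(u)+\sum_ix_i\,\dd G_i(u)\,w,\qquad w(1)=G_j(y).\]
Since the brackets vanish along $u$, the solution is $w=tG_j(u)$, and $w(0)=0$. Therefore
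\begin{equation}\label{integral}
\dd\phi=A\theta\ \text{ at points with }y\in Z,\quad\text{where }\theta=\dd y-\sum_jG_j(y)\,\dd x_j.
\end{equation}

Divide the set
\[\{(x,y)\in B\times Z:|y|\le M,\ P_i(y)=0\text{ for all }i,\ \det(\xi_jP_i)(y)\ne0\}\]
into polynomially many controlled smooth cells. A vector in $\ker\theta$ is a combination of the $\partial/\partial x_j+\xi_j$. If it is tangent to a cell then it is killed by all $\dd P_i$, so it is zero. Thus Theorem \ref{valence} applies on every cell. Each nondegenerate solution $x$ gives a point $(x,F(x))$ of one of the cells, lying in the fiber of $\phi$ over $F(0)$.
\end{proof}

\subsection{Curves of bounded valence}
The next claim says that a bounded holomorphic map is almost constant along a long annulus. This principle is familiar from the theory of complex cells \cite{cells}. We need it for curves whose genus is not known to be bounded.

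\begin{claim}\label{thin}
Fix $s$, $\eta>0$ and $1\le t'<t''\le2$, and let $\beta=(t''-t')/4$. Let $\Gamma$ be a Riemann surface, possibly disconnected, without compact components. Let $h:\Gamma\to\{w\in\C^s:\|w\|<t''\}$ be proper and holomorphic, and let $z:\Gamma\to\C^*$ be holomorphic. Assume that each of $z,h_1,\dots,h_s$ takes almost every value at most $\nu$ times, where $\nu\ge1$. Then there is a union $E$ of $\poly_{s,\eta,\beta}(\nu)$ unit intervals such that
\[\{\|h(p)\|:\ \|h(p)\|\le t'+\beta,\ \log|z(p)|\notin E\}\]
has measure at most $\eta$.
\end{claim}

\begin{proof}
Measure lengths and areas on $\Gamma$ through $h$. The total area is at most $4\pi s\nu$. Let $\rho=\beta/(20\nu)$ and $\kappa=\rho^2/(2\pi\nu)$. Choose $\lambda_0<\dots<\lambda_q$, with $q$ polynomial in $\nu$, such that $[\lambda_0,\lambda_q]$ contains the values of $\log|z|$ on the compact set $\{\|h\|\le t'+\beta\}$ and each set $\{\lambda_l<\log|z|<\lambda_{l+1}\}$ has area at most $\kappa$.

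Consider one of these intervals $(a,b)$, of length greater than $2$. Let $\ell(\lambda)$ be the length of the level $\{\log|z|=\lambda\}$. On almost every level $\int|\dd\arg z|\le2\pi\nu$, so Cauchy--Schwarz gives $\int_a^b\ell^2\le2\pi\nu\kappa=\rho^2$. Choose regular values $a'\in(a,a+1)$ and $b'\in(b-1,b)$ with $\ell\le\rho$, and let $\Gamma'=\{a'\le\log|z|\le b'\}$.

The boundary of $\Gamma'$ has at most $2\nu$ compact components, because $z$ maps each onto a circle. On its other components $\|h\|\ge t''-\rho$, by properness. Let $p\in\Gamma'$ satisfy $\|h(p)\|\le t'+2\beta$. Then $h(p)$ is within $\rho$ of $h(\partial\Gamma')$. Otherwise $h(\Gamma')$ would contain a closed analytic curve in the ball of radius $\rho$ about $h(p)$, passing through the center, and by Lelong's inequality its area would be at least $\pi\rho^2>\kappa$. Hence the numbers $\|h(p)\|$, for such $p$, lie in $2\nu$ intervals of length $3\rho$. As $6\nu\rho<\beta$, some $t\in(t'+\beta,t'+2\beta)$ is not a value of $\|h\|$ on $\Gamma'$.

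The set $\Gamma''=\Gamma'\cap\{\|h\|<t\}$ is then compact and open in $\Gamma'$. If it is nonempty, $z$ makes it a branched cover of the annulus $\{a'\le\log|\zeta|\le b'\}$, of some degree $\mu\le\nu$. The polynomial
\[R_i(\zeta,w)=\prod_{p\in\Gamma'',\,z(p)=\zeta}(w-h_i(p)),\]
with factors repeated according to multiplicity, is holomorphic in $\zeta$ and bounded by $4^\mu$ for $|w|\le2$. Its constant Laurent coefficient $R_i^0(w)$ is monic of degree $\mu$. If $\log|\zeta|\in[a'+L,b'-L]$ and $L\ge1$, Cauchy's estimates give $|R_i-R_i^0|\le4^{\mu+1}e^{-L}$. So over this smaller annulus $h_i$ stays within $16e^{-L/\nu}$ of the roots of $R^0_i$, and the values of $\|h\|$ have measure at most $32s\nu e^{-L/\nu}$.

Choose $L$, polynomial in $\nu$, with $32qs\nu e^{-L/\nu}\le\eta$, and let $E$ cover the closed $(L+1)$-neighborhood of $\{\lambda_0,\dots,\lambda_q\}$.
\end{proof}

\subsection{Logarithmic charts}

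\begin{defn}\label{chart}
A \emph{chart} consists of an open set $U\sub(\C^*)^n$, a holomorphic map $F:U\to\C^N$ with $F_j=z_j$ for $j\le n$, and functions $h_i=a_i(F)/b_i(F)$, $i=1,\dots,s$. Here $z_j\,\partial F/\partial z_j=G_j(F)$, the $G_j$, $a_i$, $b_i$ are polynomial, and $b_i(F)$ has no zeros. Put $U_t=\{z\in U:\|h(z)\|\le t\}$. The chart has \emph{size} $M\ge1$ if:
\begin{enumerate}[(i)]
\item $n$, $N$, $s$, $\sup|F|$, the degrees of $G_j,a_i,b_i$, and the absolute values of the coefficients of the $G_j$ are at most $M$;
\item $(z_1e^{w_1},\dots,z_ne^{w_n})\in U$ whenever $z\in U_{1+1/M}$ and $\|w\|<1/M$;
\item each system obtained by equating $n$ of the functions $z_j,h_i$ to constants has at most $M$ nondegenerate solutions in $U_{1+1/M}$.
\end{enumerate}
\end{defn}

By (ii), $U_t$ is closed in $(\C^*)^n$ for $t\le1+1/M$. The product of two charts of size $M$ has size $O_M(1)$, since a nondegenerate system in (iii) splits into one for each factor.

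\begin{thm}\label{bezout}
In a chart of size $M$, a system $P_1(F)=\dots=P_n(F)=0$ with $\deg P_i\le d$ has at most $\poly_M(d)$ nondegenerate solutions in $U_1$.
\end{thm}

\begin{proof}
Let $1+1/M=t_0>t_1>\dots>t_n=1$ be equally spaced. We show by induction on $k$ that a system with $k$ equations $P_i(F)=0$, and $n-k$ equations of the form $z_j=c$ or $h_i=c$, has $\poly_M(d)$ nondegenerate solutions in $U_{t_k}$. For $k=0$ this is (iii).

Let $k\ge1$ and let $\Sigma$ be a finite set of such solutions. Choose $\eps>0$ smaller than all $|z_j|$ on $\Sigma$, and append the functions $\eps/z_j$ to $h$. Omit the equation $P_1(F)=0$. The other equations define an analytic subset of $\{\|h\|<t_{k-1}\}$, whose components through $\Sigma$ are curves. Let $\Gamma$ be the normalization of their union. The map $h$ is proper from $\Gamma$ to the polydisc of radius $t_{k-1}$. Outside a discrete subset $\Delta$ of $\Gamma$, the $n-1$ equations have independent differentials and $P_1(F)\ne0$.

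For all but countably many $c$, the points of $\Gamma$ with $z_j=c$, or with $h_i=c$, are distinct nondegenerate solutions of a system to which the inductive hypothesis applies. So we may use Claim \ref{thin} for each $z_j$, with $\nu=\poly_M(d)$, $t'=t_k$, $t''=t_{k-1}$ and $\eta=\beta/(2n)$. We obtain a set of $t\in(t_k,t_k+\beta)$, of positive measure, for which the values of every $\log|z_j|$ on
\[\gamma=\{p\in\Gamma:\|h(p)\|=t\}\]
lie in $\poly_M(d)$ unit intervals. Choose such a $t$ which is a regular value of every $|h_i|$ and for which $\gamma$ misses $\Delta$. By the argument principle,
\[\#\Sigma\le\frac1{2\pi}\int_\gamma|\dd\arg P_1(F)|=\frac1{2\pi}\int_0^{2\pi}\#\{p\in\gamma:\arg P_1(F(p))=\sigma\}\,\dd\sigma.\]
For almost every $\sigma$, each point counted on the right is, for some $i$, a nondegenerate solution of the following $2n$ real equations: the real and imaginary parts of the equations of $\Gamma$, together with
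\[|a_i(F)|^2=t^2|b_i(F)|^2,\qquad\im(e^{-\sqrt{-1}\sigma}P_1(F))=0.\]
These have degree $O_M(1)\cdot d$ in $\re F$ and $\im F$. In the real coordinates $\log|z_j|$, $\arg z_j$, conditions (i) and (ii) show that Theorem \ref{noeth} applies to $(\re F,\im F)$ on a ball about any point of $\gamma$, of radius depending only on $M$. By the choice of $t$, $\poly_M(d)$ such balls cover $\gamma$. Hence $\#\Sigma\le\poly_M(d)$.
\end{proof}

\subsection{The structure $\RLN$}
We recall the definitions of \cite{LN}. An \emph{LN cell} $\CC$ is built one complex coordinate at a time. The fiber is $\{0\}$, a disc of constant radius, a punctured disc $\{0<|z_j|<|r_j|\}$ or an annulus $\{|r_j'|<|z_j|<|r_j|\}$, and the radii are nowhere vanishing LN functions of the previous coordinates. An \emph{LN function} is an element of a finitely generated algebra of bounded holomorphic functions which is stable under $\partial/\partial z_j$ for disc coordinates, and under $z_j\partial/\partial z_j$ for the others. For $0<\delta<1$, the extension $\CC^\delta$, when it exists, is the LN cell obtained by dividing the outer radii by $\delta$ and multiplying the inner ones by $\delta$. The \emph{real part} of a cell is the set where all coordinates are real, and those of punctured discs and annuli are positive. Functions are \emph{real} if they are real on this set, and cells are real if their radii are. By $\RLN$ we mean the structure generated by the real LN functions on real cells $\CC^\delta$, restricted to the real part of $\CC$.

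\begin{fact}\label{monom}
Let $f$ be bounded and holomorphic on $\CC^\delta$, and let $\delta<\delta'<1$. The restriction of $f$ to $\CC^{\delta'}$ is definable in $\Ran$. If $f$ has no zeros then this restriction equals $z^\alpha e^u$, with $\alpha\in\Z^n$ and $u$ bounded and holomorphic.
\end{fact}

The first statement comes from the Laurent expansion in normalized monomials, and the second is the monomialization lemma; see \cite{cells}. In particular $\RLN$ is a reduct of $\Ran$.

A chart is \emph{real} if $G_j,a_i,b_i$ have real coefficients and $F$ is real on $U\cap\R^n_{>0}$. Its \emph{trace} is the set $\{F(x):x\in U\cap\R_{>0}^n,\ \|h(x)\|<1\}$.

\begin{claim}\label{generate}
The structure $\RLN$ is generated by traces of real charts of finite size.
\end{claim}

\begin{proof}
Let $f$ be a real LN function on $\CC^\delta$. Splitting each disc into its center and a punctured disc, using the reflections $z_j\mapsto-z_j$, and dropping the coordinates which vanish, we may assume that all fibers are punctured discs or annuli. Take $U=\CC^\delta$. Let $F$ consist of the coordinates and of generators of the algebras which contain $f$ and the radii. Replacing each generator $u(z)$ by $(u(z)+\overline{u(\bar z)})/2$ and $(u(z)-\overline{u(\bar z)})/2\sqrt{-1}$ makes the data real. Let $h$ consist of the functions $z_j/r_j$ and $r_j'/z_j$. Then $\{\|h\|<1\}=\CC$, so the trace is definable in $\RLN$ and defines the restriction of $f$.

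For large $M$, condition (i) is clear, and (iii) follows from Fact \ref{monom} and uniform finiteness in $\Ran$. For (ii) we show, by induction on the number of coordinates, that for $\delta<\delta'<\delta''<1$ the cell $\CC^{\delta'}$ contains the logarithmic polydiscs of some fixed radius about all points of $\CC^{\delta''}$. Given this for the base, Fact \ref{monom} and Cauchy's estimates show that the logarithms of the last radii vary uniformly little on small polydiscs. This gives the statement for the whole cell.
\end{proof}

\section{Sharpness of expansions by leaves}\label{s-leaves}

The result of this section is a general criterion, Theorem \ref{compl}, which reduces sharpness to a bound for existential sets. We fix a sharp structure $\CS$.

\subsection{Leaves and existential sets}

\begin{defn}\label{leaf}
A \emph{leaf over $\CS$} is a set $L\sub\R^n$, together with an $\CS$-definable set $U\supseteq L$ and an $\CS$-definable family of linear subspaces $\cD_x\sub\R^n$, $x\in U$, such that:
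\begin{enumerate}[(i)]
\item $L$ is closed in $U$;
\item if $\psi$ is a $C^1$ map from a $C^1$ manifold into $U$, and the spaces $\dd\psi_w^{-1}(\cD_{\psi(w)})$ have constant dimension, then $\psi^{-1}(L)$ is a $C^1$ submanifold whose tangent spaces are these spaces.
\end{enumerate}
\end{defn}

Every $\CS$-definable set $L$ is a leaf, with $U=L$ and $\cD_x=\R^n$. Fix a collection of leaves which includes these, and assign to each a complexity, at least that of $(U,\cD)$. The sets of $\CS$ keep their complexities. Let $\CR$ be the expansion of $\CS$ by this collection.

A set is \emph{existential} of complexity $(\CF,d)$ if it is defined by a formula of length at most $\CF$, built with $\wedge,\vee,\exists$ from leaves of complexity $(\CF,d)$. Such a set is a union of $O_\CF(1)$ projections of \emph{basic} sets
\[A\cap L_1\cap\dots\cap L_q.\]
Here $A$ is controlled in $\CS$, $q=O_\CF(1)$, and the $L_i$ are cylinders over leaves, in disjoint groups of variables. The $L_i$ are themselves leaves, with data $(U_i,\cD_i)$.

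A $C^2$ cell $C\sub\bigcap U_i$ of $\CS$ is \emph{adapted} if $TC\cap\cD_1\cap\dots\cap\cD_j$ has constant dimension for every $j$. In that case $C\cap L_1\cap\dots\cap L_j$ is a closed $C^1$ submanifold of $C$ with these tangent spaces, by induction on $j$. By cell decomposition and induction on dimension, $A\cap\bigcap U_i$ is a disjoint union of polynomially many controlled adapted cells.

\begin{thm}\label{compl}
Assume that $\CR$ is o-minimal and that existential sets of complexity $(\CF,d)$ have at most $\poly_\CF(d)$ components. Then the smallest filtration which contains the leaves, with their complexities, and satisfies (i) and (ii) of Definition \ref{def-sharp} is presharp. Hence $\CR$ is sharp.
\end{thm}

For the rest of the section we make these assumptions, and ``definable'' refers to $\CR$.

\subsection{Elementary functions}
For a locally Lipschitz function $f$, the Clarke gradient $\partial f(x)$ is the convex hull of the limits of $\nabla f(x_j)$ as $x_j\to x$. We use its standard properties \cite[Chapter 2]{Cl}. Condition (ii) below is a version of the conservative fields of Bolte and Pauwels \cite{BP}.

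\begin{defn}
A locally Lipschitz function $f:\R^n\to\R$ is \emph{elementary} of complexity $(\CF,d)$ if there is an existential set $\Lambda\sub\R^n\times\R\times\R^n$ of this complexity such that:
\begin{enumerate}[(i)]
\item $(x,f(x),p)\in\Lambda$ for all $x$ and all $p\in\partial f(x)$;
\item every definable curve $(x(t),u(t),p(t))$ in $\Lambda$ satisfies $u'=p\cdot x'$ for all but finitely many $t$.
\end{enumerate}
\end{defn}

Polynomials are elementary. Call a subset of $\R^n\times\R$ \emph{thin} if its fibers over $\R^n$ are finite.

\begin{claim}\label{elem}\leavevmode
\begin{enumerate}[(a)]
\item The graph of an elementary function lies in a controlled thin existential set.
\item Linear combinations, maxima and minima of two elementary functions, and compositions of one with an affine map, are elementary and controlled.
\item If $f(x,y)$ is elementary and tends to $+\infty$ as $|y|\to\infty$, locally uniformly in $x$, then $g(x)=\min_yf(x,y)$ is elementary and controlled.
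\item Let $W\sub\R^n$ be a closed $C^1$ submanifold, whose components may have different dimensions. If its normal bundle is a controlled existential set then $\delta_W$ is elementary and controlled.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Project $\Lambda$ to the variables $(x,u)$. If a fiber contained an interval, definable choice would give a curve in $\Lambda$ with $x'=0$ and $u'=1$.

For the other parts, let $\conv\Lambda$ be obtained by taking convex hulls in $p$, for each fixed $(x,u)$. By Carath\'eodory's theorem it is a controlled existential set. It inherits (ii) from $\Lambda$, as one sees by choosing the $n+1$ points definably along a curve. In each case below, (ii) is checked in the same way, by choosing the quantified variables along a curve.

(b) For $af_1+bf_2$ use the triples $(x,au_1+bu_2,ap_1+bp_2)$ with $(x,u_i,p_i)\in\Lambda_i$. For maxima and minima use $\conv(\Lambda_1\cup\Lambda_2)$. For $f(Tx+b)$ use the triples $(x,u,{}^tTp)$ with $(Tx+b,u,p)\in\Lambda$. Condition (i) is given by the sum, maximum and chain rules.

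(c) The minimizers are locally bounded, so $g$ is locally Lipschitz. If $g$ is differentiable at $x$ and $y$ is a minimizer, then $f-g$ has a minimum at $(x,y)$, and hence $(\nabla g(x),0)\in\partial f(x,y)$. The graph of $\partial f$ is closed. Passing to limits, we see that (i) holds for
\[\conv\{(x,u,p):\exists y\ ((x,y),u,(p,0))\in\Lambda\}.\]

(d) Where $\dist(x,W)^2$ is differentiable its gradient is $2(x-y)$, with $y$ a nearest point of $W$. So (i) holds for this function and
\[\conv\{(x,|x-y|^2,2(x-y)):y\in W,\ x-y\perp T_yW\}.\]
Condition (ii) holds because $(x-y)\cdot y'=0$. Now take the minimum with $1$.
\end{proof}

\subsection{Good sets}
A function is \emph{approximable} of complexity $(\CF,d)$ if it is a locally uniform limit of elementary functions of this complexity. For fixed $(\CF,d)$ this class is closed under locally uniform limits. Claim \ref{elem}(b) holds for approximable functions as well. A set $X$ is \emph{good} of complexity $(\CF,d)$ if it is closed and definable and $\delta_X$ is approximable of this complexity.

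\begin{claim}\label{good}
Each of the following sets, if it is definable, is good and controlled:
\begin{enumerate}[(a)]
\item the zero set of an approximable function;
\item the closure of a projection of a good set;
\item the closure of an increasing union, or a decreasing intersection, of good sets of a common complexity;
\item $\Cl(X\setminus Y)$, for good $X$ and $Y$.
\end{enumerate}
\end{claim}

\begin{proof}
If $X=\{f=0\}$ then
\[\delta_X(x)=\lim_{\lambda\to\infty}\min\Bigl(1,\min_y\bigl(|x-y|^2+\lambda|f(y)|\bigr)\Bigr).\]
If $Y$ is the projection of $X$ along the variables $y$ then
\[\delta_Y(x)=\lim_{\lambda\to\infty}\min_y\bigl(\delta_X(x,y)+|y|^2/\lambda\bigr).\]
Both limits are monotone, hence locally uniform by Dini's theorem. For fixed $\lambda$, replace $|f|$ by nonnegative elementary approximations, and $\delta_X$ by elementary approximations with values in $[0,1]$. Only $|y-x|\le1$, respectively $|y|^2\le\lambda$, affects the value, so the resulting functions converge locally uniformly. By Claim \ref{elem} they are elementary, of a complexity which does not depend on $\lambda$. This proves (a) and (b).

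In (c) the functions $\delta$ converge pointwise and are $2$-Lipschitz. For (d), apply (a) and (c) to the sets $X\cap\{\delta_Y\ge1/j\}$.
\end{proof}

By (a), closed balls are good, and good sets are stable under union, intersection and product with $\R$. A set is \emph{constructible} of complexity $(\CF,d)$ if it is a Boolean combination of at most $\CF$ good sets of this complexity.

\begin{claim}\label{proj}
A projection of a constructible set is constructible and controlled.
\end{claim}

\begin{proof}
Write the set as a union of $O_\CF(1)$ differences $X_i\setminus Y_i$ of controlled good sets. For $t\ge1$, let $K_t$ be the projection of the compact set
\[\bigcup_i\{x\in X_i:|x|\le t,\ \delta_{Y_i}(x)\ge1/t\}.\]
This is an increasing definable family of good sets of a common controlled complexity. We show that the union $S$ of any such family is constructible and controlled, by induction on $\dim S$. The empty set is good. For $S\ne\emptyset$ put
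\[X=\Cl(S),\qquad Y=\bigcap_t\Cl(X\setminus K_t).\]
Both are controlled good sets by Claim \ref{good}. A point of $X\setminus Y$ belongs to some $K_t$, so
\[S=(X\setminus Y)\cup\bigcup_t(K_t\cap Y).\]
The set $K_t\cap Y$ lies in the frontier of $X\setminus K_t$, so its dimension is less than $\dim S$. The definable set $S\cap Y$ is a countable union of these sets, and by Baire's theorem its dimension is also less than $\dim S$. Apply the inductive hypothesis to the family $K_t\cap Y$. The number of steps is bounded by the ambient dimension plus one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compl}]
Let $L\sub\R^n$ be a leaf. Divide $U$ into polynomially many adapted cells, with controlled parametrizations $\psi_\nu:\R^{k_\nu}\to U$, $\nu=1,2,\dots$. View $\R^{k_\nu}$ as a subspace of $\R^n$. Then
\[W=\bigcup_\nu\{(\psi_\nu(w),w,\nu):\psi_\nu(w)\in L\}\]
is a closed $C^1$ submanifold of $\R^{2n+1}$ which projects onto $L$. By Definition \ref{leaf}(ii), its normal bundle is the intersection of a cylinder over $L$ with a controlled set of $\CS$. So $W$ is good, and $L$ is constructible and controlled.

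A set of complexity $(\CF,d)$ in our filtration is obtained from leaves by $O_\CF(1)$ Boolean operations, products with $\R$ and projections. By Claim \ref{proj} it is constructible and controlled. It therefore remains to bound the number $k$ of components of a good set $X\sub\R$.

Choose a point in each component and a point in each gap between consecutive components. The function $\delta_X$ vanishes at the former and is positive at the latter. So a close elementary approximation $f$ takes every value in some interval at least $k-1$ times. The graph of $f$ lies in a controlled thin existential set $Z\sub\R^2$. Since $\dim Z\le1$, the existential set $\{x:(x,u)\in Z\}$ is finite for all but finitely many $u$, and then has polynomially many points by assumption. Hence $k\le\poly_\CF(d)$. The last statement of the theorem follows from Fact \ref{presharp}.
\end{proof}

\section{Sharpness of $\RLN$ and of Pfaffian closures}\label{s-LN}

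We now verify the assumptions of Theorem \ref{compl} for two collections of leaves.

\begin{thm}\label{LNsharp}
The structure $\RLN$ is sharp.
\end{thm}

\begin{proof}
Let $\CS$ be the real field, and let $L$ be the trace of one of the charts of Claim \ref{generate}, of size $M$. With $Z$ as in the proof of Theorem \ref{noeth}, put
\[U'=\{y\in Z:y_1,\dots,y_n>0,\ a_i(y)^2<b_i(y)^2\text{ for all }i\},\]
and let $\cD_y$ be the span of the $G_j(y)$. Since $U_1$ is closed in $(\C^*)^n$, $L$ is closed in $U'$. Near a point $y^0\in L$ consider the map $y\mapsto\phi(x,y)$, where $\phi$ is as in that proof and $x_j=\log(y_j/y_j^0)$. Its fiber through $y^0$ is locally $L$, and by \eqref{integral} the kernel of its differential at $y\in Z$ is $\cD_y$. By the constant rank theorem, $L$ is a leaf with data $(U',\cD)$. We give it a format which is at least $M$.

Products of charts are charts, so a basic set has the form $A\cap(L\times\R^l)$, where $L$ is the trace of a chart of size $O_\CF(1)$. We may assume that $A=\{P_0=0,\ Q_1>0,\dots,Q_r>0\}$, with polynomial total degree. Let $Q$ be the product of the $Q_i$, the $b_i^2-a_i^2$ and $y_1,\dots,y_n$. Add a variable $t$, and put
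\[P=P_0^2+(1-tQ)^2,\qquad W=L\times\R^{l+1},\qquad X=\{w\in W:P(w)=0\}.\]
The basic set is a union of components of the projection of $X$, and $X$ is closed in the ambient space. We bound the number of components $X_\nu$ of $X$.

Choose $R$ such that each $X_\nu$ meets $\{|w|<R\}$, and let $B=\{|w|\le R+3\}$. The compact sets $X_\nu\cap B$ have disjoint compact neighborhoods in $W\cap B$, and $P>0$ on their relative boundaries. So for large $\lambda$ and all $|a|<1$, the function $\lambda P+|w-a|^2$ has a local minimum on $W$ in each of these neighborhoods. For almost every $a$ it is a Morse function on $W$. In the coordinates $x_j$ on $L$ and the linear coordinates on $\R^{l+1}$, its critical points are given by equations of polynomial degree in $F(x)$ and the linear coordinates. After an affine change of the latter, they lie in $(0,1)$ at our finitely many minima. We can then regard them as coordinates of punctured discs, and Theorem \ref{bezout} bounds the number of minima. Theorem \ref{compl} now applies.
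\end{proof}

\begin{thm}\label{pfaff}
The Pfaffian closure of a sharp structure is sharp.
\end{thm}

\begin{proof}
A Rolle leaf $L$ of an $\CS$-definable form $\omega$ is a leaf, with $\cD=\ker\omega$. Indeed, in Definition \ref{leaf}(ii) either $\psi$ is transverse to $L$, or $\psi^*\omega=0$. In the second case $\psi^{-1}(L)$ is open, by uniqueness for differential equations with $C^1$ coefficients. We give $L$ the complexity of $(U,\cD)$.

The bound for a basic set $A\cap L_1\cap\dots\cap L_q$ is obtained by Khovanskii's induction on $\dim A$ (see \cite{Kh,Sp}). We may assume that $A$ is an adapted cell, which we identify with $\R^k$, and that $k>0$. Let $\cD'=TA\cap\bigcap\cD_i$.

Suppose that $\dim\cD'>0$. For each $w$, the points $a$ with $w-a\perp\cD'_w$ form a proper affine subspace. So for some $a$ the controlled set $A'=\{w:w-a\perp\cD'_w\}$ has dimension less than $k$. Every component of the closed manifold $A\cap\bigcap L_i$ meets $A'$, at a point nearest to $a$, and we conclude by induction.

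Suppose that $\cD'=0$, and let $j$ be least with $TA\cap\cD_1\cap\dots\cap\cD_j=0$. Then $A\cap L_1\cap\dots\cap L_{j-1}$ is a curve, with polynomially many components by the first case. The form $\omega_j$ vanishes nowhere on it, so each component meets $L_j$ at most once.

By Fact \ref{speis} and Theorem \ref{compl}, each $\CS_{i+1}$ is sharp, and the sets of $\CS_i$ are controlled in it. To a set of complexity $(\CF,d)$ in $\CS_i$ assign the complexity $(\CF+i,d)$, and close under (ii) of Definition \ref{def-sharp}. A set of format $\CF$ in the resulting filtration of $\CP(\CS)$ is controlled in $\CS_\CF$, so this filtration is presharp. Fact \ref{presharp} gives a sharp filtration, in which every set of format $\CF$ is again controlled in some $\CS_i$ with $i=O_\CF(1)$.
\end{proof}

These two theorems and Corollary \ref{deriv} of the Appendix prove Theorem \ref{main2}, and with it Corollary \ref{main3}.

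\section{Definability of theta functions and projective embeddings}\label{s-theta}

It remains to show that the maps of \cite{PS} are definable in $\CP(\RLN)$. The uniformization of the universal abelian variety is treated in \cite{LN}. We include the argument in the form we need, and then recover the theta functions themselves from the heat equation. Note that $\CP(\RLN)$ defines $\exp$ and $\arctan$, and so the complex exponential on every horizontal strip.

\subsection{The classical maps}
For $a,b\in\R^g$,
\[\teta ab(z,\tau)=\sum_{n\in\Z^g+a}\exp\bigl(\pi i({}^tn\tau n+2\,{}^tn(z+b))\bigr),\qquad\vartheta=\teta00.\]
Let $\varphi^D$ be the map with homogeneous coordinates $\teta c0$, $c\in D^{-1}\Z^g/\Z^g$. By Lefschetz's theorem, $\varphi^D(\cdot,\tau)$ embeds $\CE^D_\tau$ if $D_{11}\ge3$. Let $T_m$ be the set of $(z,\tau)$ such that $\im\tau$ is Minkowski reduced and, for all $j,k$,
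\[\im\tau_{11}\ge1/m,\quad|\re\tau_{jk}|\le m,\quad|\re z_j|\le m,\quad|\im z_j|\le m\im\tau_{jj}.\]
It is a convex polyhedron with nonempty interior. For every $D$ and $K$, some $T_m$ contains all $(\tau r+Dr',\tau)$ with $\tau\in\fF_g$ and $|r|,|r'|\le K$.

\begin{fact}\label{classical}\leavevmode
\begin{enumerate}[(a)]
\item The restriction of each $\teta ab$ to $T_m$ is definable in $\Rae$.
\item Let $D=4I$. The map $\Phi(z,\tau)=(\varphi^D(z,\tau),\varphi^D(0,\tau))$ is an immersion of $\C^g\times\CH_g$ onto a quasi-projective variety $X$. The fiber of $X$ over $\varphi^D(0,\tau)$ is the image of $\CE^D_\tau$.
\end{enumerate}
\end{fact}

For (a) see \cite[Section 6]{PS}. For (b) see \cite[Section 8.10]{BL} and Baily's theorem in \cite[Section 8]{PS}.

\begin{fact}[\cite{LN}]\label{flat}
Consider an algebraic flat connection on a smooth variety, with regular singularities and quasi-unipotent local monodromy. The variety has a finite cover by simply connected semialgebraic open sets on which the horizontal sections are definable in $\R_{LN,exp}$.
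\end{fact}

We recall the reason. Near a point of a normal crossings compactification, with algebraic coordinates $q$, a fundamental matrix has the form $H(q)\prod q_j^{R_j}$, where $H$ is holomorphic and the $R_j$ commute and have rational eigenvalues \cite{De}. The equations $q_j\,\partial H/\partial q_j=A_jH-HR_j$, with $A_j$ regular, show that $H$ is LN. Substituting $q_j=\zeta_jx_j(1+it_j)$, for finitely many constants $\zeta_j$, expresses its real and imaginary parts by real LN functions.

\subsection{The theta functions}

\begin{claim}\label{Phi}
The restriction of $\Phi$ to $T_m$ is definable in $\R_{LN,exp}$.
\end{claim}

\begin{proof}
Over a dense Zariski open subset of its base, $X$ is an abelian scheme with an algebraic basis $\omega$ of invariant differentials. Let $X^0$ be a smooth dense Zariski open subset of this scheme which avoids the zero section, and let $A_x$ be the fiber through $x\in X^0$. The Gauss--Manin connection on $H^1(A_x,\{0,x\})$ is an extension of the one on $H^1(A_x)$ by a trivial connection. So it and its dual are regular, with quasi-unipotent local monodromy \cite{De,Ka}. By Fact \ref{flat}, $X^0$ has a finite cover by sets $B$ on which the integrals of $\omega$ over locally constant relative cycles are definable.

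By Fact \ref{classical}(a), $\Int(T_m)\cap\Phi^{-1}(B)$ has finitely many components. On one of them, the segments from $0$ to $z$ and to the columns of $\tau$ and $D$ give relative cycles which vary continuously, and so extend to locally constant cycles on $B$. If $\omega=\Omega\,\dd z$, the integrals are $\Omega z$, $\Omega\tau$ and $\Omega D$. So on this component $(z,\tau)=\sigma(\Phi(z,\tau))$, where $\sigma$ is a definable ratio of period matrices. By Riemann's relations $\sigma$ is a holomorphic map from $B$ to $\C^g\times\CH_g$, and by analytic continuation $\Phi\circ\sigma$ is the identity.

The graph of $\Phi$ on $\Int(T_m)\cap\Phi^{-1}(X^0)$ is thus a finite union of sets $\{(\sigma(x),x):\sigma(x)\in\Int(T_m)\}$. Its closure is the graph on $T_m$.
\end{proof}

\begin{thm}\label{theta}
For every $m$, the function $(a,b,z,\tau)\mapsto\teta ab(z,\tau)$ on $[-m,m]^{2g}\times T_m$ is definable in $\CP(\RLN)$.
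\end{thm}

\begin{proof}
Write $\partial_j=\partial/\partial z_j$. All the functions $\teta c0$ satisfy the heat equations
\[\partial_j\partial_kf=2\pi i(1+\delta_{jk})\,\partial f/\partial\tau_{jk}.\]
By Claim \ref{Phi}, the set $O=\Int(T_m)\cap\{\vartheta\ne0\}$ is definable, and so are the functions $u_c=\teta c0/\vartheta$ on it, for $c\in\frac14\Z^g$. Comparing the equations for $\vartheta$ and $u_c\vartheta$ gives
\[2\,\partial_ju_c\cdot\partial_j\log\vartheta=4\pi i\,\partial u_c/\partial\tau_{jj}-\partial_j^2u_c.\]
Since $\varphi^{4I}(\cdot,\tau)$ is an immersion, at each point of $O$ some $\partial_ju_c$ is nonzero. So every $\partial_j\log\vartheta$ is definable. By the heat equations, so are the derivatives of $\log\vartheta$ in $\tau$.

On an open cell $C\sub O$ choose a branch of $\log\vartheta$. If $f$ is its real or imaginary part, then the graph of $f$ is a Rolle leaf of the definable form $\dd y-\dd f$ on $C\times\R$. So $\log\vartheta$ is definable in $\CP(\RLN)$. Its imaginary part is bounded. Otherwise its values at the points where $\vartheta>0$ would form an infinite discrete set, definable in the o-minimal structure $\CP(\Ran)$ by Fact \ref{classical}(a). Hence $\vartheta$ is definable on $C$. Finitely many such cells have dense union in $T_m$, so $\vartheta$ is definable on $T_m$.

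Finally, use the identity
\[\teta ab(z,\tau)=\exp\bigl(\pi i({}^ta\tau a+2\,{}^ta(z+b))\bigr)\,\vartheta(z+\tau a+b,\tau).\]
On our domain the argument of $\exp$ has bounded imaginary part. Since $|\im\tau_{jk}|\le\im\tau_{jj}$, the point $(z+\tau a+b,\tau)$ lies in a fixed $T_{m'}$.
\end{proof}

\subsection{Moduli spaces and families}

\begin{thm}\label{emb}
Let $\fF$ be a finite union of $Sp(2g,\Z)$-translates of $\fF_g$, and let $D$ be a polarization type. Then the restriction of $J$ to $\fF$, and the family of embeddings $(z,\tau)\mapsto\varphi^{3D}(3z,3\tau)$ on $\CX^D(\fF)$, are definable in $\CP(\RLN)$.
\end{thm}

\begin{proof}
We follow \cite[Sections 7 and 8]{PS}. By Igusa's theorem, used there, a modular form is a root of a nonzero polynomial whose coefficients are polynomials in theta constants. On $\{\tau:(0,\tau)\in T_m\}$ these coefficients are definable. On each open cell of a suitable decomposition the form is one of finitely many definable branches, and we get the rest of its graph by taking the closure. So $J$ is definable on $\fF_g$, and by invariance on $\fF$.

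Let $\gamma\in Sp(2g,\Z)$ have lower blocks $\gamma_{21},\gamma_{22}$. By the theta transformation formula \cite[Section 8.6]{BL}, the coordinates of $\varphi^{3D}(z,\gamma\tau)$ are, up to a common factor, constant multiples of functions $\teta ab(z',\tau)$, where $z'={}^t(\gamma_{21}\tau+\gamma_{22})z$. For $(z,\gamma\tau)\in\CX^{3D}(\gamma\fF_g)$ the point $(z',\tau)$ lies in a fixed $T_m$. So $\varphi^{3D}$ is definable on $\CX^{3D}(\gamma\fF_g)$. By the Siegel property \cite[Section 15]{Bo}, finitely many translates $\gamma\fF_g$ cover $\{3\tau:\tau\in\fF\}$, which gives the second statement.
\end{proof}

A suitable $\fF$ represents every polarized abelian variety of type $D$. Moreover, any $\fF$ lies in the interior of the union of the finitely many translates of $\fF_g$ which meet it. Thus Theorems \ref{main2}, \ref{theta} and \ref{emb} prove Theorem \ref{main1}.

\section{Appendix: Sharp derivatives}

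We show here that the structures of Section \ref{s-LN} have sharp derivatives, by proving a stronger property which is preserved in Theorem \ref{compl}.

\begin{defn}
A \emph{Noetherian tuple} on an open set is a controlled $C^1$ map $G$ to $\R^N$, with $N=O_\CF(1)$, whose partial derivatives are polynomials in $G$ of polynomial degree. A definable map $f$ on an open set $O$ is \emph{piecewise Noetherian} if there are polynomially many controlled open sets, with union dense in $O$, on each of which $f$ is part of a Noetherian tuple. A sharp structure is piecewise Noetherian if all its definable maps are, with bounds depending only on their complexity.
\end{defn}

The real field is piecewise Noetherian. Indeed, a semialgebraic function satisfies piecewise an equation $P(x,f)=0$ with $P_u(x,f)\ne0$, and we take $G=(x,f,1/P_u(x,f))$.

Say that a function $f$ \emph{satisfies controlled equations} if, for every $i$, there is a nonzero real polynomial $P$ of polynomial degree such that generically
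\[P(f,\partial_if,\dots,\partial_i^kf)=0,\qquad k=O_\CF(1).\]

\begin{claim}\label{ade}
In a sharp structure, a controlled function which satisfies controlled equations is piecewise Noetherian.
\end{claim}

\begin{proof}
Fix $i$. Near a generic point, let $Q$ be a partial derivative of $P$ of maximal order among those which are nonzero polynomials and vanish identically on $(f,\dots,\partial_i^kf)$. The derivative of $Q$ in the last variable which it involves gives a function $S_i$ which is nonzero at the point. Differentiating $Q=0$, we express $\partial_i^{k+1}f$ as a polynomial in $f,\dots,\partial_i^kf$ and $1/S_i$. There are polynomially many choices of $Q$, and each is valid on a controlled open set. On the intersections of these sets, over all $i$, the functions $\partial^\beta f$, $\beta\in\{0,\dots,k\}^n$, and $1/S_1,\dots,1/S_n$ generically form a Noetherian tuple.
\end{proof}

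\begin{prop}\label{pn}
In Theorem \ref{compl}, if $\CS$ is piecewise Noetherian then so is $\CR$, for the filtration given by Fact \ref{presharp}.
\end{prop}

\begin{proof}
We shall twice use the following remark. Suppose that a function $u$ and the components of a vector field $\xi$ are polynomials of polynomial degree in a Noetherian tuple of length $N$. Then so are $u,\xi u,\dots,\xi^Nu$. Counting dimensions, these $N+1$ polynomials in $N$ variables satisfy a nonzero relation of polynomial degree.

We fix $i$ and find an equation in $\partial_i$ for three classes of functions in turn.

\smallskip
\noindent\emph{Elementary functions.}
Let $f$ be elementary, with graph contained in the thin existential set $Z$ of Claim \ref{elem}(a). By continuity the graph is a union of cells of a decomposition compatible with $Z$, so $f$ is controlled in $\CR$. Consider the basic sets $A\cap\bigcap L_j$ whose projections $(x,u)$ make up $Z$. On an adapted cell $C$, identified with a Euclidean space, let $\xi$ be the shortest vector in $TC\cap\bigcap\cD_j$ with $\dd x(\xi)=\partial_i$, or $0$ if there is none. Both $u$ and $\xi$ are controlled in $\CS$, so they are part of Noetherian tuples on polynomially many open pieces of $C$. The rest of $C$ has smaller dimension, and we repeat the construction on it. We end with polynomially many pieces, and by the remark with a relation among the $\xi^ru$ on each.

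By definable choice, lift $x\mapsto(x,f(x))$ to a map $s$ into the basic sets. Near a generic $x_0$, the map $s$ is $C^1$ with values in one piece of one cell $C$. So $x$ is a submersion on the manifold $W=C\cap\bigcap L_j$ near $s(x_0)$. Since $Z$ is thin, $u$ is locally constant on its fibers, and hence $u=f\circ x$ there. The field $\xi$ is tangent to $W$ and lifts $\partial_i$, so $\xi^ru=(\partial_i^rf)\circ x$ on $W$ near $s(x_0)$. The product of the relations is the required equation.

\smallskip
\noindent\emph{The function $\delta_X$, for $X$ good.}
Let $f_j\to\delta_X$ be elementary functions of a fixed complexity, with equations $P_j$ of norm one. Passing to a subsequence, $P_j\to P\ne0$. We claim that $g_j=\partial_i^r(f_j-\delta_X)$ tends to zero locally in measure, for each $r$. Assume this for $r$. The complexity of $g_j$ is bounded independently of $j$. Hence, on each line in the $i$-th direction, the part of the $C^1$ locus where $|g_j|\le\eps$ and $|\partial_ig_j|\ge\eta$ has a bounded number of components, each of length at most $2\eps/\eta$. Fubini's theorem gives the claim for $r+1$. Along a further subsequence the derivatives converge almost everywhere, so $\delta_X$ satisfies the equation $P$.

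\smallskip
\noindent\emph{Arbitrary functions.}
Let $f$ have complexity $(\CF,d)$ in $\CR$. By Fact \ref{presharp}, its graph is a union of polynomially many projections $(x,u)$ of components $Y^\circ$ of sets $Y$ which are controlled in the presharp filtration. Let $Y'$ be the set of points of $Y$ near which $u$ is constant on the fiber of $x|_Y$. Then $Y^\circ\sub Y'$, and the projection of $Y'$ is thin. Let $X$ be the closure of this projection. It is constructible and controlled by the proof of Theorem \ref{compl}, and being closed it is good, by Claim \ref{good}(d). By the previous case and Claim \ref{ade}, $\delta_X$ is piecewise Noetherian.

On each piece write $(x,u)-\frac12\nabla\delta_X=(\rho',\rho'')$, with $\rho''$ the last coordinate. Where $\partial\rho'/\partial x$ is invertible, let $\xi$ be the field in the $x$-directions with $\dd\rho'(\xi)=\partial_i$. Adjoin the coordinates and $1/\det(\partial\rho'/\partial x)$ to the Noetherian tuple. The remark gives a relation among the $\xi^r\rho''$.

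Each $X$ has dimension at most that of the graph of $f$. So near a generic point the graph coincides with one of the sets $X$, and is differentiable to any prescribed order. There $(\rho',\rho'')$ is the nearest point map to the graph. Thus $\partial\rho'/\partial x$ is invertible, $\rho''=f\circ\rho'$, and $\xi^r\rho''=(\partial_i^rf)\circ\rho'$. The pieces are dense, so by continuity the product of all the relations is an equation for $f$. Claim \ref{ade} completes the proof.
\end{proof}

\begin{cor}\label{deriv}
The structures $\RLN$ and $\CP(\RLN)$ have sharp derivatives.
\end{cor}

\begin{proof}
Both are piecewise Noetherian, by Proposition \ref{pn} and the last sentence of the proof of Theorem \ref{pfaff}. Given $f$, on each piece $\partial^\beta f$ is a polynomial of degree $\poly_\CF(d,|\beta|)$ in the Noetherian tuple. So its restriction $f_\beta$ to the union of the pieces has format $O_\CF(1)$ and degree $\poly_\CF(d,|\beta|)$.

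The complement of the pieces meets almost every line parallel to an axis in a finite set. It follows that $f$ is $C^r$ near a point exactly when $f$ is continuous near it and every $f_\beta$ with $|\beta|\le r$ extends continuously to a neighborhood of it. These are $\poly_\CF(r)$ conditions of bounded format. On the open set which they define for $r=|\alpha|$, the graph of $\partial^\alpha f$ is the closure of the graph of $f_\alpha$.
\end{proof}

\end{document}
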